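\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\IF}{{\mathbb{F}}}
\newcommand{\IQ}{{\mathbb{Q}}}
\newcommand{\IZ}{{\mathbb{Z}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bR}{{\mathbf{R}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\let\la=\lambda
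\let\eps=\epsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Endotrivial modules for arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the group of trivial source endotrivial modules, and hence the abstract structure of the group of endotrivial modules, for every finite group in every characteristic. To do so we reduce the problem to quasi-simple groups and solve it for the groups of Lie type in non-defining characteristic, including their exceptional covers.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a finite group, $k$ an algebraically closed field whose characteristic $p$ divides $|G|$, and $S$ a Sylow $p$-subgroup of $G$. The endotrivial $kG$-modules are the invertible objects of the stable module category. They form a finitely generated abelian group $T(G)$, which Carlson and Th\'evenaz determined for $p$-groups \cite{CT04,CT05}. For general $G$ the open part of the problem is the finite group
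$$K(G)=\ker\big(\Res^G_S:T(G)\longrightarrow T(S)\big)$$
of trivial source endotrivial modules, which contains $X(G)=\Hom(G,k^\times)$. Indeed, unless $S$ is cyclic, generalised quaternion or semi-dihedral, we have
$$T(G)\cong K(G)\oplus\IZ^{n_G}.$$
Here $n_G$ is the number of classes of maximal elementary abelian $p$-subgroups of rank $2$, increased by one if $G$ has $p$-rank at least $3$ \cite{CMN06}. The three remaining types of Sylow subgroup are treated in \cite{MT07,CMT13}.

Lassueur and Mazza \cite{LM} computed $T(G)$ for the Schur covers of the symmetric and alternating groups, extending \cite{CMN09,CHM}, in the hope that the general problem would reduce to quasi-simple groups. The answer is also known for $p$-soluble groups \cite{CMT11,NR}, for groups of Lie type in characteristic $p$ \cite{CMN06}, for sporadic groups and their covers \cite{LMspor,Gr,Cr}, and for groups with dihedral or semi-dihedral Sylow $2$-subgroups \cite{KL15,KL16,KL22}. Building on work of Balmer \cite{Ba} and Carlson--Th\'evenaz \cite{CT15}, Grodal \cite{Gr} described $K(G)$ in terms of $p$-local subgroups.

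Two steps were missing. One is the reduction to quasi-simple groups, towards which Lassueur and Th\'evenaz \cite{LT} dealt with normal $p'$-subgroups. The other is the case of groups of Lie type in non-defining characteristic, known for the linear groups \cite{CMN14,CMN16} and for some symplectic groups \cite[Theorem~I]{Gr}. Both steps are proposed in the introduction of \cite{Gr}. Joint work of Carlson, Grodal, Mazza and Nakano on the second, by $\Phi_d$-local methods, is announced there and in \cite{CGMN}, but to our knowledge it has not appeared. We carry out both steps, following that suggestion for the second.

To state the results, put
$$G_0=\langle N_G(Q)\mid 1\neq Q\leq S\rangle .$$
Thus $G_0=G$ unless $G$ has a strongly $p$-embedded subgroup, in which case $G_0$ is the smallest one containing $S$. Put also
$$A=O_{p'}(G),\qquad H=O^{p'}(G/A),\qquad G^*=G/[G,A],\qquad H^*=O^{p'}(G^*),$$
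so that $H^*$ is a central extension of $H$ by a $p'$-group. We count the Tits group among the sporadic groups. We write $\SL^+=\SL$ and $\SL^-=\SU$, and $m_p$ for the $p$-part of an integer $m$.

\begin{thmA}
Let $G$ be a finite group of order divisible by $p$.
\begin{enumerate}[\rm(1)]
\item If $(p,H)$ does not occur in Table~\ref{tab:main}, then $K(G)\cong X(G_0)$ by restriction.
\item If $(p,H)$ occurs in Table~\ref{tab:main}, then $G_0=G$ and $K(H^*)$ is as listed. Moreover $K(G)/X(G)$ is isomorphic to the subgroup of $K(H^*)$ formed by the modules whose Green correspondent, a linear character of $N_{H^*}(S)$, extends to $N_{G^*}(S)$.
\end{enumerate}
\end{thmA}

\begin{table}[htbp]
\caption{The exceptions. Here $Z=Z(H^*)$, and $L.p$ is the extension of $L$ by a field automorphism of order $p$.}\label{tab:main}
$$\begin{array}{|c|l|c|}
\hline
p&H&K(H^*)\\
\hline\hline
\text{odd}&\fA_{2p+1}&\IZ/4\\
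\text{odd}&\fA_n,\ \ 2p+2\leq n<3p&\IZ/2\\
2&\fA_6,\ \ M_{10}&X(Z)\\
\hline
2&\PSL_2(q),\ \ q>5,\ q\equiv\pm3\ (\mathrm{mod}\ 8)&\IZ/3\\
3&\PSL_3^\eps(q),\ \ q>4,\ (q-\eps)_3=3&(\IZ/2)^2\\
5&\Sp_8(2)&\IZ/2\\
5&F_4(2)&\IZ/2\oplus X(Z)\\
5&{}^2E_6(2)&X(O_2(Z))\\
7&F_4(2)&X(Z)\\
\hline
5&\Sp_4(2^5).5&\IZ/2\\
7&G_2(2^7).7&\IZ/2\\
7&{}^2G_2(3^7).7&\IZ/3\\
13&{}^2F_4(2^{13}).13&\IZ/2\\
\hline
\text{any}&\text{sporadic simple, no strongly $p$-embedded subgroup}&\text{\cite{LMspor,Gr,Cr}}\\
\hline
\end{array}$$
\end{table}

\begin{thmB}
Let $L$ be a quasi-simple group with centre of order prime to $p$ and with a non-cyclic Sylow $p$-subgroup $S$. Suppose that $\bar L=L/Z(L)$ is of Lie type, but is neither alternating nor of Lie type in characteristic $p$. Then $K(L)$ is trivial, except possibly in the following cases.
\begin{enumerate}[\rm(1)]
\item $p=2$ and $L=\PSL_2(q)$ with $q\equiv\pm3\pmod 8$. Then $K(L)\cong\IZ/3$.
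\item $p=3$ and $\bar L=\PSL_3^\eps(q)$ with $(q-\eps)_3=3$. Then $K(L)\cong X(N_L(S))$, which is $(\IZ/2)^2$ if $L$ is simple.
\item $p=5$ and $\bar L\in\{\Sp_8(2),F_4(2),{}^2E_6(2)\}$, or $p=7$ and $\bar L=F_4(2)$. Then $K(L)$ is given by Table~\ref{tab:main}.
\end{enumerate}
\end{thmB}

In particular, suppose that $H$ is not a sporadic group. Then $X(G_0)$ has index at most $4$ in $K(G)$, and
$$T(G)\cong X(G_0)\oplus\IZ^{n_G}\qquad\text{whenever $G$ has $p$-rank at least $3$.}$$

The first four rows of the table and the row for $\PSL_3(q)$ go back to the papers cited above, and simple endotrivial modules for some of the other small groups were found in \cite{LMS,LMal}. The sporadic entries are quoted and not recomputed. The proof uses the classification of finite simple groups and data from \cite{ATLAS,GLS}. We do not discuss generators of the torsion-free part of $T(G)$.

Section~\ref{sec:pre} collects the background, and Section~\ref{sec:red} contains the reduction to quasi-simple groups. After preparations in Section~\ref{sec:tori}, Theorem~B is proved for $p=2$ in Section~\ref{sec:two}, for odd $p$ in Section~\ref{sec:odd}, and for the exceptional covers in Section~\ref{sec:exc}. Theorem~A is proved in Section~\ref{sec:all}.

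\section{Preliminaries}\label{sec:pre}

A simple group is \emph{of Lie type in characteristic $\ell$} if it has the form $\bG^F/Z(\bG^F)$, where $\bG$ is a simple simply connected algebraic group in characteristic $\ell$ and $F$ is a Steinberg endomorphism. Its universal covering group is $\bG^F$, except in finitely many cases where the multiplier has an additional \emph{exceptional} $\ell$-part \cite[Table~6.1.3]{GLS}. By Tits' theorem \cite[Theorem~24.17]{MT}, $\bG^F$ is perfect unless it is one of
\begin{equation}\label{eq:tits}
\SL_2(2),\ \SL_2(3),\ \SU_3(2),\ \Sp_4(2),\ G_2(2),\ {}^2B_2(2),\ {}^2G_2(3),\ {}^2F_4(2).
\end{equation}

\subsection{Background results on endotrivial modules}\

For $[M]\in K(G)$ and a nontrivial $p$-subgroup $Q$, the Tate cohomology group $\hat H^0(Q,M)$ has dimension one. It therefore affords a character $\la_Q\in X(N_G(Q))$. The character $\la_S$ is the Green correspondent of $M$, so it determines $[M]$.

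\begin{thm}[{\cite[Theorem~D]{Gr}}]\label{thm:grodal}
The map $[M]\mapsto\la=(\la_Q)_Q$ is an isomorphism from $K(G)$ onto the group of all families of characters $\la_Q\in X(N_G(Q))$ such that
\begin{enumerate}
\item[\rm(L1)] $\la_{Q^g}(x^g)=\la_Q(x)$ for all $g\in G$ and $x\in N_G(Q)$;
\item[\rm(L2)] $\la_Q$ and $\la_R$ agree on $N_G(Q)\cap N_G(R)$ whenever $Q\leq R$.
\end{enumerate}
Here $Q$ and $R$ may range over all nontrivial $p$-subgroups, or only over the nontrivial elementary abelian ones.
\end{thm}

We identify $K(G)$ with this group of families and write it multiplicatively. Restriction to a subgroup of order divisible by $p$ amounts to restricting each $\la_Q$. The next lemma is standard.

\begin{lem}\label{lem:basic}
\begin{enumerate}[\rm(1)]
\item If $1\neq Q\leq S$, $N_G(S)\leq N_G(Q)$ and $\la_Q=1$, then $\la=1$. Hence $K(G)=X(G)$ if $O_p(G)\neq1$, and $K(G)=1$ if $N_G(S)=S$.
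\item Restriction $K(G)\to K(G_0)$ is an isomorphism.
\item If $B$ is a normal $p'$-subgroup of $G$, then inflation identifies $K(G/B)$ with the group of those $\la$ for which every $\la_Q$ is trivial on $C_B(Q)$.
\end{enumerate}
\end{lem}

Part (1) follows from (L2), and part (2) is in \cite{MT07,Gr}. For part (3), note that $N_{G/B}(QB/B)\cong N_G(Q)/C_B(Q)$, and that for $Q\leq R$ an element normalising $R$ and $QB$ normalises $Q=R\cap QB$.

We call a subgroup $Y\leq G$ \emph{$p$-centralised} if $p$ divides $|C_G(Y)|$.

\begin{lem}\label{lem:cent}
Let $\la\in K(G)$ and let $Y$ be $p$-centralised. Then $\la^Y:=\la_Q|_Y$ does not depend on the choice of a nontrivial $p$-subgroup $Q\leq C_G(Y)$. The characters $\la^Y$ are compatible with inclusion and conjugation.
\end{lem}

\begin{proof}
By (L2) we may replace $Q$ by a Sylow $p$-subgroup of $C_G(Y)$ containing it. Two of these are conjugate under $C_G(Y)$, so they give the same character of $Y$ by (L1). The last assertion is then clear.
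\end{proof}

We say that $\la$ is \emph{trivial on $Y$} if $\la^Y=1$. This holds whenever $Y$ lies in a $p$-centralised subgroup which is perfect or generated by $p$-elements. Arguments of this kind originate in \cite{CMN14,CMN16}.

The following is a form of \cite[Theorem~5.1]{CT15}.

\begin{lem}\label{lem:abelian}
Suppose that $S$ is abelian. Put $N=N_G(S)$ and
$$J=\langle N\cap O^{p'}(C_G(Q))\mid 1\neq Q\leq S\rangle .$$
Then $\la\mapsto\la_S$ is an isomorphism $K(G)\cong X(N/J)$.
\end{lem}

\begin{proof}
By (L2), $\la_S$ is trivial on $J$. Conversely let $\nu\in X(N/J)$. The Frattini argument gives $N_G(Q)=O^{p'}(C_G(Q))N_N(Q)$ for $1\neq Q\leq S$, so $\nu|_{N_N(Q)}$ extends uniquely to $\la_Q\in X(N_G(Q))$. Since $N$ controls fusion in $S$, this defines a family satisfying (L1). For $Q\leq R\leq S$, the characters $\la_Q$ and $\la_R$ agree on the normaliser of $S$ in $N_G(Q)\cap N_G(R)$, and (L2) follows.
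\end{proof}

\begin{thm}[\cite{CMT11,NR}]\label{thm:pnil}
If $G$ is $p$-nilpotent of $p$-rank at least $2$, then $K(G)=X(G)$.
\end{thm}

\subsection{Defining characteristic and alternating groups}\

In this subsection $L$ is quasi-simple with centre of order prime to $p$. The two propositions are known, and we include short proofs in the form we need.

\begin{prop}[\cite{CMN06}]\label{prop:def}
If $L/Z(L)$ is of Lie type in characteristic $p$ and has BN-rank at least $2$, then $K(L)=1$.
\end{prop}

\begin{proof}
By inflation we may take $L=\bG^F$. Then $N_L(S)=ST$ for a maximally split torus $T$. Since $\bG$ is simply connected, $T$ is generated by its intersections with the groups $O^{p'}(P)$, where $P$ runs over the minimal parabolic subgroups properly containing $ST$. Each $P$ is proper in $L$, and $\la_{O_p(P)}$ is trivial on $O^{p'}(P)$. So $\la_S=1$ by (L2).
\end{proof}

\begin{prop}[\cite{CMN09,CHM,Gr,LM,KL16,KL22}]\label{prop:alt}
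Suppose that $L/Z(L)=\fA_n$.
\begin{enumerate}[\rm(1)]
\item If $p$ is odd and $n>2p$, then $K(L)$ is $\IZ/4$ for $n=2p+1$, is $\IZ/2$ for $2p+2\leq n<3p$, and is trivial for $n\geq3p$.
\item If $p=2$ and $n\geq6$, then $K(L)=1$ unless $L=3.\fA_6$. Moreover $K(M_{10})=1$ and $K(3.\fA_6)\cong K(3.M_{10})\cong\IZ/3$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) As $n\geq p+4$, we may take $L=\fA_n$ by \cite[Theorem~B(2)]{LM}. Write $n=mp+b$ with $0\leq b<p$, and let $B\cong C_p^m$ be generated by the $p$-cycles in $S$. Then $N_L(S)\leq N_L(B)$. The group $\tilde N=N_{\fS_n}(B)=(\AGL_1(p)\wr\fS_m)\times\fS_b$ is generated by $B$ and by odd permutations of three kinds: a $(p-1)$-cycle $a_i$ on the $i$-th orbit of $B$, involutions $\tau_{ij}$ swapping two orbits, and transpositions $c\in\fS_b$. Let $J\trianglelefteq\tilde N$ be generated by the intersections of $\tilde N$ with the $m$ subgroups $\fA_{n-p}$ that fix one of these orbits pointwise.

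If $m\geq3$, then $J$ contains $B$ and all $a_ia_j$, $a_i\tau_{ij}$ and $a_ic$, so $J=N_L(B)$. Each $\fA_{n-p}$ is perfect and centralises a subgroup of order $p$ of $B$, whence $\la_B=1$.

If $m=2$, then $S=B$ and $J$ is the group of Lemma~\ref{lem:abelian}. The quotient $\tilde N/J$ is $C_2\wr C_2$ for $b=1$ and $C_2\times C_2$ for $b\geq2$. Its even part is cyclic of order $4$ and $2$ respectively.

(2) The Sylow $2$-subgroups of $\fA_n$ and $M_{10}$ are self-normalising, and $K(3.\fA_7)=1$ by \cite[Proposition~6.1]{LM}. In $3.\fA_6$ and $3.M_{10}$, with centre $Z$, the normaliser of a nontrivial elementary abelian $2$-subgroup is $Z\times Y$, where $Y$ is a $2$-group or $\fS_4$. By Theorem~\ref{thm:grodal}, each character of $Z$ therefore defines exactly one $\la$.
\end{proof}

\begin{rem}
Two small cases deserve a comment. For $p=3$ we have $K(\SL_4(2))=K(\fA_8)\cong\IZ/2$, so this group must be excluded from \cite[Theorem~1.1]{CMN16} as stated in its arXiv version. For $p=2$, the summand $X(2.\fA_4)\cong\IZ/3$ must be added to \cite[Theorem~A(1)]{LM} when $n=4$.
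\end{rem}

\section{Reduction to quasi-simple groups}\label{sec:red}

We begin with two lemmas on normal subgroups. A related argument for subgroups of direct products appears in \cite[\S2]{CMN16}.

\begin{lem}\label{lem:subnormal}
If $L$ is a subnormal subgroup of $G$ of order divisible by $p$, then restriction induces an injection $K(G)/X(G)\to K(L)/X(L)$.
\end{lem}

\begin{proof}
We may assume that $L$ is normal. Suppose that $\la\in K(G)$ restricts to $\mu\in X(L)$. By (L1), $\mu$ is $G$-invariant. So $L_1=\ker\mu$ is normal in $G$, and $Q=S\cap L_1\neq1$. We have $G=L_1N_G(Q)$, and $\la_Q$ is trivial on $N_{L_1}(Q)$. Hence $\la_Q$ extends to some $\chi\in X(G/L_1)$. As $N_G(S)\leq N_G(Q)$, Lemma~\ref{lem:basic}(1) gives $\la\chi^{-1}=1$.
\end{proof}

\begin{lem}\label{lem:extend}
Let $L\trianglelefteq G$ have index prime to $p$. Then $\la\in K(L)$ is the restriction of an element of $K(G)$ if and only if $\la_S$ extends to a linear character of $N_G(S)$.
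\end{lem}

\begin{proof}
The condition is clearly necessary. Suppose that $\nu\in X(N_G(S))$ extends $\la_S$, and let $M$ and $\tilde M$ be the Green correspondents of $\la_S$ in $L$ and of $\nu$ in $G$. Since $G=LN_G(S)$, the module $M$ is $G$-stable. Now $\nu$ is a summand of $\Ind_{N_L(S)}^{N_G(S)}\la_S$, so $\tilde M$ is a summand of $\Ind_{N_L(S)}^G\la_S$. As $\tilde M$ has vertex $S$, it is a summand of $\Ind_L^GM$. Thus $\Res^G_L\tilde M\cong M^{\oplus m}$ for some $m$. The Brauer quotient of $\tilde M$ at $S$ is $\nu$, so $m=1$. Therefore $\tilde M$ is endotrivial and extends $M$.
\end{proof}

The first part of the next result is essentially due to Lassueur and Th\'evenaz \cite{LT}.

\begin{thm}\label{thm:red}
Suppose that $G=G_0$.
\begin{enumerate}[\rm(1)]
\item If $G$ has $p$-rank at least $2$, then inflation $K(G^*)\to K(G)$ is an isomorphism.
\item If $K(G)\neq X(G)$, then $G$ has $p$-rank at least $2$ and $G/A$ is almost simple. The group $G^*$ has a unique component $L$, whose centre is a central $p'$-subgroup of $G^*$, and $K(G)/X(G)$ embeds in $K(L)$ by restriction.
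\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\la\in K(G)$. By Theorem~\ref{thm:pnil} its restriction to $AS$ is some $\mu\in X(AS)$. Let $1\neq Q\leq S$. Then $A=[A,Q]C_A(Q)$, and $\mu$ is trivial on $[A,Q]$ and equal to $\la_Q$ on $C_A(Q)$. Hence $\mu|_A$ is invariant under $N_G(Q)$. As $G=G_0$, it is $G$-invariant, so trivial on $[G,A]$. Lemma~\ref{lem:basic}(3) now applies.

(2) If $S$ has a unique subgroup of order $p$, then this subgroup is normal in $G_0=G$, and $K(G)=X(G)$. So the $p$-rank is at least $2$. By (1) we may assume that $G=G^*$, that is, $A$ is central. Since $O_p(G)=1$, the Fitting subgroup of $G$ is $A$. Hence $G$ has a component, and each component has order divisible by $p$ and centre inside $A$.

Suppose that $L_1$ and $L_2$ are distinct components. Each is perfect and $p$-centralised in $L_1L_2$. The normaliser of a Sylow $p$-subgroup of $L_1L_2$ is the product of its intersections with $L_1$ and $L_2$. It follows that $K(L_1L_2)=1$, contrary to Lemma~\ref{lem:subnormal}. So there is a unique component $L$, and $C_G(L)=A$. A further application of Lemma~\ref{lem:subnormal} completes the proof.
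\end{proof}

\section{Groups of Lie type and their Sylow tori}\label{sec:tori}

In Sections~\ref{sec:tori}--\ref{sec:odd}, $\bG$ is simple and simply connected in characteristic $\ell\neq p$, and $\bG^F$ is quasi-simple. We put
$$Z=O_p(Z(\bG^F)),\qquad L=\bG^F/Z,$$
and assume that $L$ satisfies the hypotheses of Theorem~B. For $\la\in K(L)$, the characters $\la_Q$ and $\la^Y$ are also viewed as characters of the corresponding subgroups of $\bG^F$.

Suppose first that $F$ is a Frobenius endomorphism for an $\IF_q$-structure. Let $e$ be the order of $q$ modulo $p$ if $p$ is odd, and modulo $4$ if $p=2$. Let $\bS$ be a Sylow $e$-torus, so that $|\bS^F|=\Phi_e(q)^a$, where $a$ is the multiplicity of $\Phi_e$ in the order polynomial of $\bG^F$. Put $N=N_{\bG^F}(\bS)$, and fix an $F$-stable maximal torus $\bT\geq\bS$.

Let $V$ be the cocharacter group of $\bS$ tensored with $\IQ$. The minimal polynomial of $F$ on $V$ is irreducible, so $V$ is a vector space of dimension $a$ over the field $\IQ[F]$. By a \emph{subtorus} we mean an $F$-stable subtorus $\bR$ of $\bS$. Subtori correspond to $\IQ[F]$-subspaces of $V$, and we write $\rk\bR$ for the dimension of the subspace. Then $|\bR^F|=\Phi_e(q)^{\rk\bR}$. We use three known facts.

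\begin{enumerate}
\item[(T1)] The group $N/C_{\bG^F}(\bS)$ is generated by elements acting on $V$ as reflections, that is, centralising a subtorus of rank $a-1$ \cite[Theorem~3.4]{BM}.
\item[(T2)] The group $N$ contains the normaliser of a Sylow $p$-subgroup of $\bG^F$, with the following possible exceptions: $p=2$ and $\bG^F=\Sp_{2n}(q)$, $n\geq1$; or $p=3$ and $\bG^F$ is $G_2(q)$, or $\SL_3^\eps(q)$ with $(q-\eps)_3=3$ \cite[Theorems~5.14 and 5.19]{Ma07}.
\item[(T3)] If $p$ is odd, then $\bG^F$ has $p$-rank $a$ \cite[Theorem~4.10.3]{GLS}. In particular $a\geq2$ under our hypotheses.
\end{enumerate}

Call a subtorus $\bR$ \emph{large} if $O_p(\bR^F)\not\leq Z$. The image of $C_{\bG^F}(\bR)$ in $L$ is then $p$-centralised. If $Z=1$, every nontrivial subtorus is large. If $Z\neq1$, then $e\leq2$ and $\bR^F\cong(\IZ/\Phi_e(q))^{\rk\bR}$. So if $Z$ is cyclic, every subtorus of rank at least $2$ is large.

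For a nontrivial subtorus $\bR$, the group $\bM=C_\bG(\bR)$ is a proper Levi subgroup, and $[\bM,\bM]$ is simply connected. A \emph{factor} of $\bM$ is the product of an $F$-orbit of simple components of $[\bM,\bM]$. Thus $[\bM,\bM]^F$ is the direct product of the groups $\bK^F$, with $\bK$ a factor. We call $\bK$ \emph{small} if $\bK^F$ is not perfect. By \eqref{eq:tits}, a small factor is simple, and
\begin{equation}\label{eq:small}
q=3,\ \bK^F=\SL_2(3),\qquad\text{or}\qquad q=2,\ \bK^F\in\{\SL_2(2),\SU_3(2),\Sp_4(2)\}.
\end{equation}

\begin{lem}\label{lem:root}
Let $\bR$ be a subtorus.
\begin{enumerate}[\rm(1)]
\item For each root $\alpha$ of $(\bG,\bT)$ there is a subtorus $\bR'\leq\bR\cap\ker\alpha$ with $\rk\bR'\geq\rk\bR-1$.
\item Suppose that $\rk\bR\geq2$ and that $\bK$ is a small factor of $C_\bG(\bR)$. Then there is a subtorus $\bR'\leq\bR$ with $\rk\bR'\geq\rk\bR-1$ such that $\bK$ lies in a simple factor $\bK'$ of $C_\bG(\bR')$ of larger Lie rank.
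\end{enumerate}
\end{lem}

\begin{proof}
(1) The root $\alpha$ defines a $\IQ$-linear form on the subspace of $V$ belonging to $\bR$. This form equals $\mathrm{Tr}_{\IQ[F]/\IQ}\circ f$ for some $\IQ[F]$-linear form $f$. Let $\bR'$ correspond to $\ker f$.

(2) The root system of $\bG$ is irreducible. So some root $\beta$ is not a root of $\bK$ and is not orthogonal to all roots of $\bK$. Since $[\bK,\bK]\bT$ is a Levi subgroup, $\beta$ is not in the span of the roots of $\bK$. Apply (1) to $\beta$. The simple component $\bK'$ of $C_\bG(\bR')$ containing $\bK$ is $F$-stable and has $\beta$ as a root.
\end{proof}

The next proposition is the main step towards Theorem~B.

\begin{prop}\label{prop:gen}
Suppose that $a\geq2$ and that all subtori of rank $a-1$ are large. Let $\la\in K(L)$ be trivial on $\bK^F$ for every small factor $\bK$ of $C_\bG(\bR)$ and every subtorus $\bR$ of rank $a-1$. Put $Q=O_p(\bS^F)Z/Z$. Then $\la_Q$ is trivial on $N$.
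\end{prop}

\begin{proof}
Let $\bM$ run over the centralisers of the subtori of rank $a-1$. By hypothesis $\la$ is trivial on each $[\bM,\bM]^F$.

By Lemma~\ref{lem:root}(1), every root of $\bG$ is a root of some $\bM$. As $\bG$ is simply connected, the coroots span the cocharacter group $Y(\bT)$. So $Y(\bT)$ is the sum of the cocharacter groups of the $F$-stable tori $\bT\cap[\bM,\bM]$. The isomorphism $\bT^F\cong Y(\bT)/(F-1)Y(\bT)$ is natural in the torus. Hence $\bT^F$ is generated by its intersections with the groups $[\bM,\bM]^F$, and $\la$ is trivial on $\bT^F$.

Lang's theorem gives $\bM^F=\bT^F[\bM,\bM]^F$, so $\la$ is trivial on each $\bM^F$. If $\bM=C_\bG(\bR)$, then $1\neq O_p(\bR^F)Z/Z\leq Q$, and (L2) shows that $\la_Q$ is trivial on $N\cap\bM^F$. These intersections contain $C_{\bG^F}(\bS)$, so they generate $N$ by (T1).
\end{proof}

\begin{rem}\label{rem:ree}
For odd $p\neq\ell$, the Sylow $p$-subgroups of ${}^2B_2(q)$ and ${}^2G_2(q)$ are cyclic. Those of ${}^2F_4(q)$, $q=2^{2m+1}\geq8$, are non-cyclic precisely when $p$ divides one of the numbers $d=q-1$, $q+1$, $q\pm\sqrt{2q}+1$. In that case let $\bS$ be a maximal torus with $|\bS^F|=d^2$. The minimal polynomial of $F$ on $V$ is $x^2-q$, $x^2+q$ or $x^2\pm\sqrt{2q}\,x+q$. So $V$ is a plane over a quadratic field, and we put $a=2$.

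The group $N/\bS^F$ is the reflection group $D_{16}$, $G_{12}$ or $G_8$ respectively, so (T1) holds. For $p\geq5$, (T2) holds as well; see \cite[\S8]{Ma07} and \cite{Ma91}. The factors have fixed points $\SL_2(q)$ or ${}^2B_2(q)$, so none is small. Proposition~\ref{prop:gen} and its proof therefore apply without change.
\end{rem}

\section{Groups of Lie type for $p=2$}\label{sec:two}

\begin{prop}\label{prop:two}
Let $p=2$. Then $K(L)\cong\IZ/3$ if $L=\PSL_2(q)$ with $q\equiv\pm3\pmod8$, and $K(L)=1$ otherwise.
\end{prop}

\begin{proof}
By Kondrat'ev's theorem \cite{Ko}, $L$ is simple with self-normalising Sylow $2$-subgroups unless it belongs to one of the following families:
\begin{enumerate}[\rm(a)]
\item $\PSL_2(q)$ with $q\equiv\pm3\pmod8$;
\item ${}^2G_2(q)$;
\item $\PSp_{2n}(q)$ with $n\geq2$ and $q\equiv\pm3\pmod8$;
\item the groups of type $A_n$ or ${}^2A_n$ with $n\geq2$, or $E_6$ or ${}^2E_6$, where $q>3$.
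\end{enumerate}

(a) Here $S$ is a Klein four group and $N_L(S)\cong\fA_4$. So $J=S$ in Lemma~\ref{lem:abelian}, and $K(L)\cong\IZ/3$.

(b) Here $N_L(S)\cong2^3{:}7{:}3$, and the centraliser of an involution is $2\times\PSL_2(q)$ with $q\geq27$. The normal subgroup $J$ thus contains an element of order $3$, so $J=N_L(S)$.

(c) We have $(n,q)\neq(2,3)$, since $\PSp_4(3)\cong\SU_4(2)$. A Sylow $2$-subgroup $P$ of $\Sp_{2n}(q)$ lies in the stabiliser $Y=\SL_2(q)\wr\fS_n$ of an orthogonal decomposition of the natural module into $n$ planes. These planes are exactly the two-dimensional commutator spaces of the elements $g\in P$ with $g^2\neq1$. So $Y$ contains the normaliser of $P$.

Let $Q\neq1$ be the image in $L$ of $Z(\SL_2(q)^n)$. Each direct factor $\SL_2(q)$ lies in a perfect subgroup $\Sp_{2n-2}(q)$ which centralises an involution of $Q$. Since $\fS_n$ is generated by involutions, $\la_Q$ is trivial on $Y$, and $\la=1$.

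(d) Suppose first that $a=1$. Then $L=\SL_3^\eps(q)$ with $q\equiv-\eps\pmod4$. The group $S$ is semi-dihedral, and $N_L(S)$ lies in the centraliser $C\cong\GL_2^\eps(q)$ of its central involution. The diagonal subgroup $T$, of order $(q-\eps)^2$, is generated by its intersections with three conjugates of the perfect group $[C,C]\cong\SL_2(q)$. So $\la$ is trivial on $T$, hence on $C=T[C,C]$, and $\la=1$.

Now let $a\geq2$. The group $Z$ is cyclic. If $a=2$, then $|Z|\leq2$ while $4$ divides $\Phi_e(q)$. So in all cases the subtori of rank $a-1$ are large. There are no small factors, because $q>3$. Proposition~\ref{prop:gen} and (T2) give $\la=1$.
\end{proof}

\section{Groups of Lie type for odd $p$}\label{sec:odd}

In this section $p$ is odd, so $Z$ is cyclic.

\begin{prop}\label{prop:L3}
If $p=3$ and $L=\PSL_3^\eps(q)$ with $(q-\eps)_3=3$, then $K(L)\cong X(N_L(S))\cong(\IZ/2)^2$.
\end{prop}

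\begin{proof}
The normaliser $N_L(S)$ is the Frobenius group $3^2{:}Q_8$, so $J=S$ in Lemma~\ref{lem:abelian}.
\end{proof}

For the rest of the section we exclude these groups.

\begin{lem}\label{lem:odd}
If $\la\in K(L)$ is trivial on $\bK^F$ for all small factors $\bK$ of the centralisers of the subtori of rank $a-1$, then $\la=1$. In particular $K(L)=1$ if $q\geq4$.
\end{lem}

\begin{proof}
If $Z\neq1$ and $a=2$, then $p=|Z|=3$ and $L=\PSL_3^\eps(q)$, with $9\mid q-\eps$ by our exclusion. So the subtori of rank $a-1$ are always large, and Proposition~\ref{prop:gen} shows that $\la_Q$ is trivial on $N$. By (T2) and Remark~\ref{rem:ree}, we are done unless $p=3$ and $L$ is $G_2(q)$ or ${}^2F_4(q)$.

In these two cases $q\geq4$. The group $\bS^F$ lies in a subgroup $Y\cong\SL_3^\eps(q)$, where $q\equiv\eps\pmod3$, which contains a Sylow $3$-subgroup $S$ of $L$. Moreover $Z(S)=Z(Y)\leq Q$ and $N_L(Z(Y))=Y.2$; see \cite[\S4.7]{GLS} and \cite{Ma91}. The outer coset of $Y.2$ contains an element of $N$ inverting $\bS$, and $Y$ is perfect. So $\la_{Z(S)}=1$ by (L2), and $\la=1$.
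\end{proof}

It remains to treat the fields with two and three elements.

\begin{prop}\label{prop:five}
Let $p\geq5$ and $q\leq3$. Then $K(L)=1$, unless $p=5$ and $L$ is $\Sp_8(2)$ or $F_4(2)$. For $p=5$ we have $K(\Sp_8(2))\cong\IZ/2$.
\end{prop}

\begin{proof}
Here $Z=1$. By \eqref{eq:small}, the only group $\bK^F$ with $\bK$ small and $p$ dividing $|\bK^F|$ is $\Sp_4(2)$, for $p=5$. It can occur only in $\Sp_{2n}(2)$ and $F_4(2)$. Leave these groups aside for the moment when $p=5$.

A factor of $C_\bG(\bR)$ which does not centralise $\bS$ contains a nontrivial $e$-torus. Its group of fixed points then has order divisible by $p$, so it is not small. Hence a small factor $\bK$ of $C_\bG(\bR)$ centralises $\bS$, and is a factor of $C_\bG(\bS)$. Lemma~\ref{lem:root}(2), applied to $\bS$, puts $\bK$ properly inside a simple factor $\bK'$ of $C_\bG(\bR')$, with $\bR'\neq1$. As $\bK$ is a simple component of $C_\bG(\bS)$, the group $\bK'$ does not centralise $\bS$. So $\bK'^F$ is perfect and $p$-centralised, and $\la$ is trivial on $\bK^F$. Lemma~\ref{lem:odd} gives $\la=1$.

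Now let $p=5$ and $L=\Sp_{2n}(2)$, so $n\geq4$. The centraliser in $L$ of a nontrivial subtorus has the form $\prod_i\GU_{m_i}(4)\times\Sp_{2m}(2)$ with $m\leq n-2$. Only the last term can give a small factor. It lies in the $5$-centralised subgroup $\Sp_{2n-4}(2)$, which is perfect if $n\geq5$. So $K(L)=1$ for $n\geq5$.

For $n=4$ we have $S\cong C_5^2$ and $N_L(S)/S\cong C_4\wr C_2$. Two subgroups of order $5$ in $S$ have centraliser $5\times\fS_6$, and the other four have centraliser $5\times\SL_2(4)$. The normaliser of a Sylow $5$-subgroup in $\fA_6$ and in $\SL_2(4)$ is $D_{10}$. So, in Lemma~\ref{lem:abelian}, $J/S$ is generated by the reflections of order $2$ in $C_4\wr C_2$. It has index $2$.
\end{proof}

The group $F_4(2)$ for $p=5$ is treated together with its double cover in Proposition~\ref{prop:excfive}.

\begin{prop}\label{prop:three}
If $p=3$ and $q=2$, then $K(L)=1$.
\end{prop}

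\begin{proof}
Here $e=2$. Let $\bK$ be a small factor of $C_\bG(\bR)$ with $\rk\bR=a-1$. By Lemma~\ref{lem:odd} it suffices to show that $\la$ is trivial on $\bK^F$.

Suppose that $a\geq4$. Small factors have Lie rank at most $2$. So at most two applications of Lemma~\ref{lem:root}(2) put $\bK$ inside a factor $\bK'$ of some $C_\bG(\bR')$, with $\bK'$ not small and $\rk\bR'\geq a-3$. If $Z\neq1$, then $\bG^F$ is $\SU_{3m}(2)$ with $m\geq2$ or of type ${}^2E_6$, and $a\geq5$. Thus $\bR'$ is large in every case, and $\la$ is trivial on the perfect group $\bK'^F$.

Suppose that $a\leq3$. The hypotheses of Theorem~B exclude $\SL_4(2)$ and $\SU_4(2)$, which leaves the following groups.

\emph{$L=\SL_n(2)$ with $5\leq n\leq7$.} Here $\bK^F$ is a natural $\SL_2(2)$, and it lies in a perfect $3$-centralised subgroup $\SL_{n-2}(2)$.

\emph{$L=\Omega_8^-(2)$.} The subtori of rank $2$ whose centraliser is not a torus have centraliser $3^2\times\Omega_4^-(2)$ or $3\times\GU_2(2)$ in $L$. So $\bK^F=\SU_2(2)$, which lies in a perfect $3$-centralised subgroup $\Omega_6^+(2)$.

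\emph{$L=\Sp_6(2)$.} Here $\bK^F$ is $\SU_2(2)$ or $\Sp_2(2)$, generated by short or by long root involutions respectively. The first lies in $\GU_3(2)$, which has centre of order $3$ and is generated by $3$-elements. So $\la$ is trivial on short root involutions. In the $3$-centralised subgroup $\Sp_4(2)\cong\fS_6$, both kinds of root involution are odd permutations. So $\la$ is trivial on long root involutions too.

\emph{$L={}^3D_4(2)$.} The centralisers of elements of order $3$ are $3\times\SL_2(8)$ and $3^{1+2}.\SL_2(3)$ \cite{ATLAS}. Both are generated by $3$-elements, so $\la$ is trivial on every $3$-centralised subgroup.
\end{proof}

\section{The exceptional covering groups}\label{sec:exc}

Let $\bar L$ be as in Theorem~B and have an exceptional multiplier. Let $\hat L$ be its largest covering group with centre of order prime to $p$, and let $E$ be the exceptional part of $Z(\hat L)$. Since the Sylow $p$-subgroups are not cyclic, \cite[Table~6.1.3]{GLS} leaves these cases:
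$$\begin{array}{ll}
p=2:&\PSU_4(3),\ \Omega_7(3),\ G_2(3);\\
p=3:&\PSL_3(4),\ \Sp_6(2),\ \PSU_6(2),\ \Omega_8^+(2),\ G_2(4),\ F_4(2),\ {}^2E_6(2);\\
p=5:&\Omega_8^+(2),\ G_2(4),\ F_4(2),\ {}^2E_6(2);\\
p=7:&F_4(2),\ {}^2E_6(2).
\end{array}$$
The Sylow $3$-subgroups of $\PSL_3(4)$ intersect trivially, so $K(L)\cong X(N_L(S))$ for its covers by Lemma~\ref{lem:basic}. We leave this group aside.

The map $K(\hat L)\to X(E)$, $\la\mapsto\la^E$, has kernel $K(\hat L/E)$. We must find its image $I$, which is invariant under $\Out(\bar L)$. A $p$-element of $\bar L$ centralising a subgroup lifts to a $p$-element centralising its preimage, so preimages of $p$-centralised subgroups are $p$-centralised. Unreferenced facts on individual groups are taken from \cite{ATLAS}.

\begin{prop}\label{prop:exctwo}
If $p=2$, then $I=1$.
\end{prop}

\begin{proof}
\emph{$G_2(3)$.} All faithful irreducible characters of $3.G_2(3)$ vanish on the preimages $g$ of elements of order $6$. So $g$ is conjugate to $gz$, where $z$ generates $E$. Since $\langle g,z\rangle$ is $2$-centralised, Lemma~\ref{lem:cent} gives $\la^E(z)=1$.

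\emph{$\Omega_7(3)$.} The group $3.\Omega_7(3)$ has a faithful character $\chi$ of degree $27$. Suppose that it splits over the subgroup $G_2(3)$. The irreducible characters of $G_2(3)$ of degree at most $27$ have degrees $1$ and $14$, and both take the value $1$ on an element $g$ of order $13$. So $\chi(g)\geq14$. This is impossible, as the centraliser of $g$ in $\Omega_7(3)$ has order $13$. Hence $\hat L$ contains $3.G_2(3)$ with centre $E$, and the previous case applies by restriction.

\emph{$\PSU_4(3)$.} One of the triple covers has a faithful character of degree $15$. The subgroup $\PSL_3(4)$ has no nontrivial irreducible character of degree less than $20$, so its preimage in this cover is $\SL_3(4)$. As $K(\SL_3(4))=1$ by Proposition~\ref{prop:def}, we get $I\neq X(E)$. The group $\Out(\bar L)\cong D_8$ acts irreducibly on $E\cong C_3^2$, so $I=1$.
\end{proof}

\begin{prop}\label{prop:excodd}
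If $p$ is odd, then $I=1$, except possibly for $F_4(2)$ with $p\in\{5,7\}$ and ${}^2E_6(2)$ with $p=5$.
\end{prop}

\begin{proof}
\emph{$\Sp_6(2)$.} This is the rotation subgroup of the Weyl group $W(E_7)$, and it contains $\fA_8$ in its standard representation of degree $7$. Its preimage in $\mathrm{Spin}(7)$ contains the non-split cover $2.\fA_8$, and therefore equals $\hat L$. For $p=3$, every endotrivial module of $2.\fA_8$ is inflated from $\fA_8$ \cite[Theorem~B(2)]{LM}.

\emph{$\PSU_6(2)$.} An outer automorphism of order $3$ permutes the three double covers, so it suffices to exclude one. The group $2.\PSU_6(2)$ is an involution centraliser in $Fi_{22}$. The subgroup $\Omega_7(3)$ of $Fi_{22}$ contains a quasi-simple group $2.\PSU_4(3)$, and by order the central involution of the latter belongs to this class. So $2.\PSU_6(2)$ contains $2.\PSU_4(3)$ with the same centre, and Proposition~\ref{prop:def} applies.

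\emph{$\Omega_8^+(2)$.} By triality it suffices to exclude the double cover $[W,W]$, where $W=W(E_8)$. The regular elements of orders $3$ and $5$ have centralisers $3\times\Sp_4(3)$ and $5\times\SL_2(5)$ in $W$ \cite{Sp}. So $-1$ lies in a perfect $p$-centralised subgroup of $[W,W]$ for $p=3$ and for $p=5$.

\emph{$G_2(4)$.} Every involution is conjugate into one factor of the subgroup $\SL_2(4)\times\SL_2(4)$ generated by long and short root subgroups. Some involutions lift to elements of order $4$. So one factor lifts to $\SL_2(5)$, which is perfect, contains $E$, and is both $3$- and $5$-centralised.

\emph{$F_4(2)$, $p=3$.} By the Curtis--Tits theorem \cite[Theorem~2.9.3]{GLS}, $\bar L$ is the universal completion of the amalgam of the subgroups $L_{ij}$ generated by the root subgroups for $\pm\alpha_i,\pm\alpha_j$. In the usual coordinates the simple roots are $e_2-e_3$, $e_3-e_4$, $e_4$ and $\frac12(e_1-e_2-e_3-e_4)$. Any two of them are orthogonal to one of the roots $e_1$, $e_1+e_2$, $e_1+e_4$. In characteristic $2$, root subgroups for orthogonal roots commute. So each $L_{ij}$ centralises a subgroup $\SL_2(2)$ and is $3$-centralised.

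Suppose that $\la^E\neq1$, and form the central product $\hat L\circ k^\times$ by identifying $E$ with $\{\pm1\}$. For $g\in L_{ij}$ with preimage $\hat g$, the element $\hat g\,\la^{\hat L_{ij}}(\hat g)^{-1}$ depends only on $g$. By Lemma~\ref{lem:cent} this gives compatible homomorphisms $L_{ij}\to\hat L\circ k^\times$. They extend to a splitting of $\hat L\circ k^\times\to\bar L$. Then $\hat L$ has a nontrivial linear character, which is absurd.

\emph{${}^2E_6(2)$, $p\in\{3,7\}$.} Since $K(\hat L/E)=1$ and $E\cong C_2^2$, we have $\la^2=1$. So $\la$ is inflated from $2^2.\bar L$, which is a subgroup of the Monster. The group $\bar L$ contains $\PSL_3(2)\times\PSL_3(4)$. The preimage $Y$ of $\PSL_3(4)$ in $2^2.\bar L$ is thus $3$- and $7$-centralised. The centralisers of elements of order $7$ in the Monster are $7\times He$ and $7^{1+4}.2.\fA_7$, so $Y$ embeds in $He$. The only involution centraliser in $He$ involving $\PSL_3(4)$ has a quasi-simple subgroup $2^2.\PSL_3(4)$ of index $2$. Hence $Y$ is perfect, and $\la^E=1$.
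\end{proof}

\begin{prop}\label{prop:excfive}
\begin{enumerate}[\rm(1)]
\item For $p=7$ we have $K(2.F_4(2))\cong X(E)$.
\item For $p=5$ we have $K(F_4(2))\cong\IZ/2$ and $K(2.F_4(2))\cong\IZ/2\oplus X(E)$.
\item For $p=5$ and $\bar L={}^2E_6(2)$ we have $K(\hat L)\cong X(E)$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case $S\cong C_p^2$. We apply Lemma~\ref{lem:abelian} to $E.\bar L$; in case (3) this suffices because $\la^2=1$ as above. Write $N=N_{\bar L}(S)$ and let $\hat N$ be its preimage.

(1) Here $N\cong7^2{:}(3\times\SL_2(3))$, and each subgroup of order $7$ has centraliser $7\times\SL_3(2)$. The factor $\SL_3(2)$ lies in a subgroup $\Sp_8(2)$, which is perfect with trivial multiplier. So the cover splits over it, and $J$ is generated by subgroups $7\times7{:}3$ of odd order. Since $H^2(\SL_2(3),\IZ/2)=0$, we have $\hat N=E\times O^2(\hat N)$. Hence $X(\hat N/J)$ maps onto $X(E)$. Finally $K(F_4(2))=1$ by Proposition~\ref{prop:five}.

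(2), (3) Here $C_{\bar L}(S)$ is $S$ for $F_4(2)$ and $S\times3$ for ${}^2E_6(2)$, and
$$W=N/C_{\bar L}(S)\cong G_8=\langle s,t\mid s^4=1,\ sts=tst\rangle .$$
The group $N$ is transitive on the subgroups $Q<S$ of order $5$, and $C_{\bar L}(Q)=Q\times Y$, where $Y$ is $\Sp_4(2)\cong\fS_6$ or $\SL_4(2)\cong\fA_8$ respectively. The group $N\cap Y$ is $5{:}4$ or $15{:}4$. It maps onto the group of reflections fixing $Q$, which we may take to be $\langle s\rangle$.

The cover splits over $Y$. For $F_4(2)$ this holds because $Y\leq\Sp_8(2)$. For ${}^2E_6(2)$, let $\hat Y$ be the preimage of $Y$. The group $E\cap[\hat Y,\hat Y]$ has order at most $2$, the order of the multiplier of $\fA_8$. Since all $Q$ are conjugate, it is invariant under an automorphism which permutes the involutions of $E$ cyclically. So it is trivial.

Let $O$ be the normal subgroup of odd order of $\hat N$ lying over $C_{\bar L}(S)$. Then $O\leq J$, and $\hat N/O$ is a central extension of $W$ by $E$. Fix a complement to $E$ in the preimage of $Y$. It provides a lift $\tilde s\in\hat N/O$ of $s$ of order $4$. Put $\tilde t=g\tilde sg^{-1}$, where $g$ is any lift of $st$. Then $\tilde t$ lifts $t$, so we may take $g=\tilde s\tilde t$, which gives $\tilde s\tilde t\tilde s=\tilde t\tilde s\tilde t$. Therefore
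$$\hat N/O=E\times\langle\tilde s,\tilde t\rangle\cong E\times W .$$
The group $O^{5'}(Y)$ is $\fA_6$ or $\fA_8$. So $J/O$ is the normal closure of $\tilde s^2$ for $F_4(2)$, and of $\tilde s$ for ${}^2E_6(2)$. Thus $\hat N/J$ is $E\times\fS_3$ or $E$ respectively, and the claims follow.
\end{proof}

The results of Sections~\ref{sec:two}--\ref{sec:exc}, together with Lemma~\ref{lem:basic}(3), prove Theorem~B.

\section{Arbitrary finite groups}\label{sec:all}

\subsection{Outer automorphisms of order $p$}\

In this subsection $A$ is central in $G$, the group $G/A$ is almost simple with socle $\bar L$, and $L$ is the component of $G$. We assume that $p$ divides $|G:LA|$.

\begin{lem}\label{lem:rankone}
If $\bar L$ is of Lie type in characteristic $p$ and has BN-rank one, then every $\la\in K(G)$ restricts trivially to $L$.
\end{lem}

\begin{proof}
The group $\Out(\bar L)$ is an extension of a $p'$-group of diagonal automorphisms by the cyclic group of field automorphisms. After conjugating, we may therefore assume that $G$ contains an element $x$ of order $p$ inducing a standard field automorphism. By restriction and inflation we pass to $\bG^F\rtimes\langle x\rangle$. Here $x$ normalises both factors of a Borel subgroup $UT$.

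The centraliser $C$ of $x$ in $\bG^F$ is a simply connected group of the same type over a subfield, or is $\SL_2(q)$ if $p=2$ and $\bG^F=\SU_3(q)$. It is generated by $p$-elements, so $\la$ is trivial on $C$. On $C_T(x)\leq C$ we have $\la_U=\la_{U\langle x\rangle}=\la_{\langle x\rangle}=1$. Since $T=[T,x]C_T(x)$, the character $\la_U$ is trivial on $UT$.
\end{proof}

\begin{prop}\label{prop:cyclic}
Suppose that $L$ has cyclic Sylow $p$-subgroups and that some $\la\in K(G)$ restricts nontrivially to $L$. Then $H$ is $\PSL_2(8).3$, ${}^2B_2(32).5$, or one of the four groups of the form $L.p$ in Table~\ref{tab:main}. For those four groups, $H^*=H$ and $K(H)$ is as listed.
\end{prop}

\begin{proof}
The prime $p$ is odd and divides $|\Out(\bar L)|$. So $\bar L$ is of Lie type in a characteristic $\ell\neq p$. As its Sylow $p$-subgroups are cyclic, it has no diagonal or graph automorphism of order $p$. As before, we may assume that $G$ contains an element $x$ of order $p$ inducing a field automorphism. Thus $x$ acts on $\bG^F$ as a Steinberg endomorphism $F_0$ with $F=F_0^p$. The only group with an exceptional multiplier and a field automorphism of odd order greater than $1$ is ${}^2B_2(8)$, whose order is prime to $3$. So $L$ is a quotient of $\bG^F$, and we pass to $\Gamma=\bG^F\rtimes\langle x\rangle$.

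Put $C=\bG^{F_0}$ and choose $Q\leq C$ of order $p$. The group $C_\bG(Q)$ is connected, and $F_0$ acts trivially on $N_\bG(Q)/C_\bG(Q)$. By Lang's theorem,
$$N_{\bG^F}(Q)=C_{\bG^F}(Q)\,N_C(Q).$$
By Burnside's theorem $C_{\bG^F}(Q)$ has a normal $p$-complement $O$, and $O=[O,x]C_O(x)$. So $\la_Q$ is determined by its restriction to $N_C(Q)$, where it equals $\la_{Q\langle x\rangle}=\la^C$. As $N_\Gamma(Q)=N_{\bG^F}(Q)\langle x\rangle$ contains a Sylow normaliser, the map
$$K(\Gamma)\longrightarrow X(C),\qquad\la\mapsto\la^C,$$
is injective. In particular $C$ is not perfect. Its Sylow $p$-subgroups are cyclic and nontrivial, so by \eqref{eq:tits} the pair $(C,p)$ is one of
$$(\SL_2(2),3),\ \ ({}^2B_2(2),5),\ \ (\Sp_4(2),5),\ \ (G_2(2),7),\ \ ({}^2G_2(3),7),\ \ ({}^2F_4(2),13).$$
In these cases $\bar L=\bG^F$ has trivial multiplier, and $\Out(\bar L)$ is cyclic with $p$-part of order $p$. Hence $H^*=H=\Gamma$.

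In the last four cases $X(C)$ has order $2$, $2$, $3$, $2$ respectively. It remains to show that each $\mu\in X(C)$ arises. We have $C_C(Q)=Q$, so $N_\Gamma(Q)/C_\Gamma(Q)\cong N_C(Q)/Q$. Thus $\mu|_{N_C(Q)}$ defines a character $\nu$ of $N_\Gamma(Q)$ which is trivial on $C_\Gamma(Q)$.

Every subgroup of order $p$ of $\Gamma$ outside $\bG^F$ is conjugate to $\langle x\rangle$ \cite[Proposition~4.9.1]{GLS}. So the nontrivial elementary abelian $p$-subgroups are the conjugates of $Q$, $\langle x\rangle$ and $Q\langle x\rangle$. Define $\la_Q=\nu$, let $\la_{Q\langle x\rangle}$ be the restriction of $\nu$, and let $\la_{\langle x\rangle}=\mu\times1$ on $N_\Gamma(\langle x\rangle)=C\times\langle x\rangle$. Extend this by (L1). Every proper inclusion is conjugate to $Q<Q\langle x\rangle$ or to $\langle x\rangle<Q\langle x\rangle$. Condition (L2) holds for the first by definition. It holds for the second because both characters equal $\mu\times1$ on its stabiliser $N_C(Q)\times\langle x\rangle$. By Theorem~\ref{thm:grodal}, $K(\Gamma)\cong X(C)$.
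\end{proof}

\subsection{Proof of Theorem A}\

Recall that $G=G_0$ if and only if the poset of nontrivial $p$-subgroups of $G$ is connected. If $G$ has $p$-rank at least $2$, then $A\leq G_0$ by coprime action, and $G_0/A=(G/A)_0$. We use the classification of groups with a strongly $p$-embedded subgroup.

\begin{thm}[{\cite[\S7.6]{GLS}}]\label{thm:embedded}
Suppose that $G$ has $p$-rank at least $2$, that $O_{p'}(G)=1$ and that $G_0\neq G$. Then $G$ is almost simple, and one of the following holds.
\begin{enumerate}[\rm(1)]
\item The socle is of Lie type and BN-rank one in characteristic $p$; or it is $\PSL_2(8)$, $\PSL_3(4)$ or $M_{11}$ with $p=3$; or ${}^2B_2(32)$, ${}^2F_4(2)'$ or $McL$ with $p=5$; or $J_4$ with $p=11$. In these cases $O_p(G_0)\neq1$.
\item The socle is $\fA_{2p}$ with $p\geq5$, and $\fA_p\times\fA_p\trianglelefteq G_0$.
\item The socle is $Fi_{22}$ with $p=5$, and $\Omega_8^+(2)\trianglelefteq G_0$.
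\end{enumerate}
Conversely, each of these simple groups has a strongly $p$-embedded subgroup, and so do $\PSL_2(8).3$ for $p=3$ and ${}^2B_2(32).5$ for $p=5$.
\end{thm}

\begin{proof}[Proof of Theorem A]
(1) Suppose first that $G=G_0$ and $K(G)\neq X(G)$. We show that $(p,H)$ occurs in Table~\ref{tab:main}. By Theorem~\ref{thm:red} we may assume that $A$ is central, that $G/A$ is almost simple with socle $\bar L$, and that some $\la\in K(G)$ restricts nontrivially to the component $L$.

Suppose that $p$ does not divide $|G:LA|$. Then $H=\bar L$, and $H$ has the same $p$-subgroups as $G/A$, so it has no strongly $p$-embedded subgroup. In particular its Sylow $p$-subgroups are not cyclic. Nor is it of BN-rank one in characteristic $p$, or $\fA_{2p}$ with $p$ odd, or $\PSL_3(4)$ with $p=3$. Since $K(L)\neq1$, Propositions~\ref{prop:def} and \ref{prop:alt} and Theorem~B show that $(p,H)$ is in the table.

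Suppose that $p$ divides $|G:LA|$. If $L$ has cyclic Sylow $p$-subgroups, then $(p,H)$ is in the table by Proposition~\ref{prop:cyclic} and the last sentence of Theorem~\ref{thm:embedded}. By Proposition~\ref{prop:def} and Lemma~\ref{lem:rankone}, $\bar L$ is not of Lie type in characteristic $p$. Two possibilities remain.

\emph{$\bar L$ is alternating or sporadic.} Then $p=2$. We have $K(\bar L)=1$ by Proposition~\ref{prop:alt} and \cite[\S4]{LMspor}, so $L$ is a triple cover, and $G$ centralises $Z(L)$. The outer automorphisms of $\fA_7$ and of the sporadic groups invert the centres of their triple covers. Among the proper extensions of $\fA_6$ by outer automorphisms, only $M_{10}$ centralises the centre \cite{ATLAS}. So $H=M_{10}$.

\emph{$\bar L$ is an exception in Theorem~B.} In case (3) of that theorem, $p$ does not divide $|\Out(\bar L)|$. In case (1), $q$ is not a square, and in case (2), $q$ is not a cube. So $G/A$ contains $\PGL_2(q)$ or $\PGL_3^\eps(q)$ respectively. The diagonal automorphism of $\PSL_3(4)$ acts without fixed points on the exceptional multiplier, so $L$ is simple. Put $P=S\cap L$. Then $N_L(P)$ is $\fA_4$ or $3^2{:}Q_8$, and the restriction of $\la_P$ to it is invariant under $\fS_4$ or $3^2{:}\SL_2(3)$ respectively. This restriction is therefore trivial, a contradiction.

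This proves (1) when $G=G_0$. In general $K(G)\cong K(G_0)$ and $(G_0)_0=G_0$, so it suffices to show that $K(G_0)=X(G_0)$ when $G_0\neq G$. If the $p$-rank is one, then $O_p(G_0)\neq1$ and this is clear. Otherwise Theorem~\ref{thm:embedded}, applied to $G/A$, shows that $G_0/O_{p'}(G_0)$ has a normal subgroup which is a nontrivial $p$-group, $\fA_p\times\fA_p$ or $\Omega_8^+(2)$. So the pair attached to $G_0$ is not in the table, and the case already proved applies.

(2) Each group $H$ in the table has $p$-rank at least $2$. It has no strongly $p$-embedded subgroup, by Theorem~\ref{thm:embedded} or, in the last row, by assumption. Hence $G=G_0$, and $K(G)=K(G^*)$ by Theorem~\ref{thm:red}(1). The subgroup $H^*$ is normal of index prime to $p$ in $G^*$, and $X(H^*)=1$. Lemmas~\ref{lem:subnormal} and \ref{lem:extend} give the description of $K(G)/X(G)$. The groups $K(H^*)$ are given by Propositions~\ref{prop:alt} and \ref{prop:cyclic}, by Theorem~B, and by \cite{LMspor,Gr,Cr} for the sporadic groups.
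\end{proof}

\end{document}
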